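# Alexander–Orbach conjecture on critical Ising clusters in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Must a critical percolation cluster in the plane have spectral dimension $4/3$? We study the plus clusters of the critical Ising model on $\mathbb Z^2$. We prove that the resistance of the incipient infinite cluster out to distance $n$ is at most $n^{2/3+o(1)}$. Its spectral dimension is therefore at least $90/61>1.475$, so the Alexander–Orbach value fails for this model. The question for Bernoulli percolation remains open.

## 1. Introduction

Alexander and Orbach [3] proposed that random walk on a critical percolation cluster returns to its starting point at time $2t$ with probability $t^{-2/3+o(1)}$, whatever the dimension. This corresponds to spectral dimension $4/3$. For Bernoulli percolation it is a theorem in high dimensions [19, 12]. In the plane it is believed to be false [1, 13].

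The difficulty is quantitative. If a cluster of diameter $n$ has volume $n^{D}$ and resistance $n^{\zeta}$, its spectral dimension should be $2D/(D+\zeta)$. To exclude $4/3$, one must decide on which side of $D/2$ the exponent $\zeta$ lies. This can be done for trees, where resistance equals length: the planar uniform spanning tree has spectral dimension $16/13$ [5]. Hambly and Kumagai [14] and Neroli [21] turned to hierarchical lattices, where resistance obeys an exact recursion. Neroli excludes $4/3$ outside a small region of exponents. A critical cluster in the plane has cycles on all scales and no such recursion. For site percolation on the triangular lattice, the walk is now known to have a scaling limit [9], but $\zeta$ is not known.

The plus spins of the planar Ising model form a second classical percolation model, which is critical at the Curie point [8]. It shares with Bernoulli percolation a nearest-neighbour Markov property, positive association, box-crossing estimates and conformal invariance. Two questions arise.

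- Can conformal invariance bound the resistance exponent sharply enough to compare it with $D/2$?
- Does the Alexander–Orbach value hold for this model?

### 1.1. Ising percolation

Write $|\cdot|$ for the supremum norm, $\Lambda_r(z)=\{x:|x-z|\le r\}$ and $\Lambda_r=\Lambda_r(0)$. Let $\mu$ be the Ising measure on $\mathbb Z^2$ at the critical temperature and zero field.

A *path* uses nearest-neighbour steps, and a *$*$-path* may also use diagonal steps. Plus paths, circuits and clusters are always nearest-neighbour. Minus paths and clusters are always taken in the $*$-sense. Let $\pi(r,R)$ be the $\mu$-probability that a plus path joins $\Lambda_r$ to $\partial\Lambda_R$, and put $\pi(n)=\pi(0,n)$.

**Definition 1.1.** An *incipient infinite cluster measure* is a subsequential weak limit $\nu$, as $N\to\infty$, of $\mu$ conditioned on a plus path from $0$ to $\partial\Lambda_N$. The plus cluster of the origin is denoted by $\mathfrak C$.

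The results hold for every such $\nu$. Give unit resistance to each edge between two plus sites. Write $\mathscr R$ for effective resistance and $p_t$ for the transition probabilities of simple random walk on $\mathfrak C$.

### 1.2. Main results

Section 2 estimates minus arms that start from an arbitrary connected plus boundary. Section 3 converts this estimate into an electrical flow. Section 4 applies the flow to the incipient infinite cluster.

**Theorem 4.3.** *Almost surely under $\nu$,*
$$\mathscr R(0,\mathfrak C\setminus\Lambda_n)\le n^{2/3+o(1)}.$$

Every path to distance $n$ has length at least $n$, so this bound comes from conduction along many paths in parallel. Section 5 deduces the main theorem.

**Theorem 5.1.** *Almost surely under $\nu$,*
$$\liminf_{t\to\infty}\frac{-2\log p_{2t}(0,0)}{\log t}\ \ge\ \frac{90}{61}\ >\ \frac43 .$$

This does not settle the original conjecture, which concerns Bernoulli percolation. Section 5 explains where the method stops.

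### 1.3. Method and related work

We grow a region inwards from the boundary of a box, absorbing each minus cluster at the moment it is touched. Arrival time is then constant on minus clusters, so its level lines carry a flow through the plus sites. The growth is slowed where a large minus cluster is likely to be hit. The best speed is the inverse square root of that likelihood. The energy of the flow is then governed by a sum of square roots of arm probabilities, and conformal invariance bounds this sum for every shape of the front.

Several ingredients have precedents. The duality between cuts and flows is that of discrete extremal length [10]. Controlling growth by harmonic measure, uniformly in the shape, recalls Kesten's bound for diffusion-limited aggregation [18]. Growth that absorbs whole faces was studied on random planar maps in [6]. The volume and return-probability arguments follow [17] and [4].

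## 2. Boundary geometry

In this section we bound the sum of the square roots of the arm probabilities along a rough boundary. We first list the known results that we use.

**Theorem 2.1.** *The critical Ising model has the following properties.*

1. *It satisfies the Markov property and the FKG inequality, and it is monotone in the boundary condition.*
2. *([11]; [23, Section 5.1].) For each $\lambda>1$, all large $r$ and every boundary condition, $\Lambda_{\lambda r}\setminus\Lambda_r$ contains a plus circuit around $\Lambda_r$ with probability at least $c(\lambda)>0$. Under $\mu$, rectangles of bounded aspect ratio have plus crossings with probability bounded below.*
3. *([23, Section 5.1].) If $A$ depends on $\Lambda_r(z)$ and $B$ on the complement of $\Lambda_{2r}(z)$, then $\mu(A\cap B)$ and $\mu(A)\mu(B)$ agree up to a universal factor.*
4. *([20].) The spin correlation satisfies $\mu(\sigma_0\sigma_x)\ge c|x|^{-1/4}$.*
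5. *([7]; see [16, 15] for rough boundaries.) Let $D_k$ be uniformly bounded, simply connected lattice domains with mesh tending to zero, converging in the Carathéodory sense with respect to a point $w$. Let $\varphi_k:D_k\to\mathbb D$ be conformal with $\varphi_k(w)=0$. Impose minus along a boundary arc $I_k$ and plus elsewhere. If the endpoints of $\varphi_k(I_k)$ converge to distinct points, then the image of the interface bounding the minus cluster of $I_k$ converges in law to $\mathrm{SLE}_3$.*
6. *([2].) An $\mathrm{SLE}_3$ in $\mathbb D$ between boundary points at distance $\theta$ reaches distance $b$ from them with probability at most $C(\theta/b)^{5/3}$.*

By monotonicity, the circuit bound in item 2 remains true when any set of sites is frozen to plus. Items 1–3 give the usual estimates
$$\pi(R)\asymp\pi(r)\pi(r,R),\qquad c\,r/R\le\pi(r,R)\le C(r/R)^c\qquad(1\le r\le R).\tag{2.1}$$
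In the Edwards–Sokal coupling, $\mu(\sigma_0\sigma_x)$ is at most the probability that a path of equal spins joins $0$ to $x$. This is at most $C\pi(|x|)^2$, so item 4 gives
$$\pi(n)\ge cn^{-1/8}.\tag{2.2}$$

**Lemma 2.2.** *Fix $\lambda>1$. The expected number of minus clusters of the annulus $\Lambda_{\lambda r}\setminus\Lambda_r$ that cross it is bounded. The bound is uniform in $r$, in the boundary condition, and in any set of sites frozen to plus.*

*Proof.* Reveal the minus clusters meeting the inner boundary one at a time. Within the annulus, each revealed cluster is shielded by plus sites. By item 2, after each crossing cluster is found, there is no further one with conditional probability at least $c$. ∎

**Definition 2.3.** A finite set $U\subset\mathbb Z^2$ is *admissible* if $U^c$ is connected. Its *front* $\partial U$ consists of its sites with a nearest neighbour in $U^c$. Let $\mu_U^+$ be the Ising measure on $U$ with plus boundary condition, and put
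$$q_U(x,s)=\mu_U^+(\text{a minus path joins }x\text{ to distance }s).$$

We identify $U$ with the union of the unit squares centred at its sites. Fix an integer $M\ge32$, write $R=Mr$, and let $z$ lie within distance $r/4$ of $U^c$. We compare two quantities.

- Consider the Ising model on $U\cap(\Lambda_{2R}(z)\setminus\Lambda_{r/2}(z))$, with plus on $U^c$ and minus on the rest of $U$. Let $a(z,r)$ be the probability that a minus path in $U$ joins $\Lambda_r(z)$ to $\partial\Lambda_R(z)$.
- Let $h_z(w)$ be the probability that Brownian motion from $w$ hits $\Lambda_{3r}(z)$ before leaving $U$. Let $h(z,r)$ be its supremum over $R/8\le|w-z|\le R/2$.

In the next two lemmas, $c$ and $C$ do not depend on $M$ or $U$.

**Lemma 2.4.** *Let $Z$ be a set of such points $z$, of diameter at most $R$, with at most one point in each square of a grid of mesh $r/8$. Then*
$$\sum_{z\in Z}h(z,r)\le C,\qquad \max_{z\in Z}h(z,r)\le CM^{-c}.$$

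*Proof.* The set $U^c$ is connected and unbounded, so any loop surrounding $\Lambda_{3r}(z)$ meets it. In each dyadic annulus between radii $3r$ and $R/8$, Brownian motion closes such a loop with probability at least $c$. This proves the second bound.

After hitting one of the boxes $\Lambda_{3r}(z)$, Brownian motion leaves $U$ before moving distance $10r$ with probability at least $c$. Within that distance it can hit only boundedly many boxes. Hence $\sum_z h_z(w)\le C$ for every $w$.

Extended by zero, $h_z$ is subharmonic outside $\Lambda_{3r}(z)$. The mean value inequality on discs of radius $R/100$ gives
$$h(z,r)\le CR^{-2}\int_{\Lambda_R(z)}h_z(w)\,dw.$$
Summing over $Z$ proves the first bound. ∎

**Lemma 2.5.** *For every $M$ and $\theta>0$ there is $r_*$ such that, for all $r\ge r_*$ and all $U,z$ as above,*
$$a(z,r)\le C\,h(z,r)^{5/3}+\theta .$$

*Proof.* See Appendix A. ∎

This lemma concerns a fixed ratio of scales. We now iterate it.

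**Theorem 2.6.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for every admissible $U$ and every square $S$ of side $s\ge1$,*
$$\sum_{x\in S\cap\partial U}\sqrt{q_U(x,s)}\le C_\varepsilon s^{1/3+\varepsilon}.$$

*Proof.* Put $L=8M$. Take nested square grids whose level-$i$ cells have side $s_i=s_0L^i$, and put $r_i=8s_i$. Call a cell a *boundary cell* if it is within distance one of $U^c$. For a level-$i$ boundary cell $Q$, choose a site $z_Q\in Q$ and put $a(Q)=a(z_Q,r_i)$.

A cell has $L^2$ children. Apply Lemma 2.5 with $\theta=L^{-4}$, taking $s_0$ large. Lemma 2.4 and Hölder's inequality give $\sum h^{5/6}\le C(L^2)^{1/6}$ and $\sum h^{5/3}\le CM^{-c}$ over the boundary children of any cell. If $M$ is large enough, those children therefore satisfy
$$\sum_Q\sqrt{a(Q)}\le L^{1/3+\varepsilon},\qquad \sum_Q a(Q)\le\tfrac12.\tag{2.3}$$

Let $Q_i(x)$ be the level-$i$ cell containing $x$. The annuli defining the numbers $a(Q_i(x))$ are disjoint. Let $k$ be maximal with $2s_k\le s$; if there is no such $k$, the claim is trivial. A minus path from $x$ to distance $s$ makes the crossing in the definition of $a(Q_i(x))$ for every $i<k$. The Markov property and monotonicity give
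$$q_U(x,s)\le\prod_{i<k}a(Q_i(x)).\tag{2.4}$$
Take square roots and sum using (2.3), starting at level zero. The square $S$ meets boundedly many level-$k$ cells, so the sum is at most $C_\varepsilon L^{k(1/3+\varepsilon)}$. ∎

The second inequality in (2.3) keeps large minus clusters apart. Call a minus cluster of a box *anchored* if it meets the boundary of the box.

**Corollary 2.7.** *Fix $\delta>0$. With $\mu$-probability at least $1-Cm^{-c}$, no two distinct anchored clusters of $\Lambda_m$ contain sites of $\Lambda_{m/2}$ within distance $100m^{1-\delta}$ of each other.*

*Proof.* Condition on the spins outside $\Lambda_m$, and on a given set $H$ meeting $\Lambda_{m/2}$ being an anchored cluster. Remove $H$ and its $*$-neighbours from $\Lambda_m$. The remaining set $U$ is admissible, and its boundary condition inside $\Lambda_m$ is plus.

Let $i_0$ be minimal with $r_{i_0}\ge200m^{1-\delta}$, and let $i_1$ be maximal with $2Mr_{i_1}\le m/4$. Suppose a second anchored cluster passes within $100m^{1-\delta}$ of $x\in H\cap\Lambda_{m/2}$. It then makes the crossings defining $a(Q_i(x))$ for $i_0\le i\le i_1$. By the product bound used in (2.4), and by (2.3), this happens for some $x$ with conditional probability at most $C2^{-(i_1-i_0)}\le Cm^{-c}$. Sum over $H$ using Lemma 2.2. ∎

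## 3. Resistance exponent

We now construct weights of small energy that make every cut in a plus cluster expensive. The *cost* of a $*$-path is the total weight of its plus sites.

**Definition 3.1.** Given $\varepsilon,\delta>0$, a box $B=\Lambda_m(z)$ is *good* if the following hold.

- **(G1)** There is a weight $w_B:B\to[0,\infty)$ with $\sum w_B^2\le m^{2/3+\varepsilon}$ and the following property. If a $*$-path in $B$ of cost less than one joins $x\in\Lambda_{m/2}(z)$ to $\partial B$, then $x$ is within distance $m^{1-\delta}$ of an anchored cluster.
- **(G2)** No two distinct anchored clusters contain sites of $\Lambda_{m/2}(z)$ within distance $100m^{1-\delta}$ of each other.

Goodness depends only on the spins in $B$.

**Theorem 3.2.** *For every $\varepsilon>0$ there are $\delta,c,C>0$ such that $\mu(\Lambda_m\text{ is not good})\le Cm^{-c}$.*

The weights come from a growth process. Choose an integer $J\ge1$ with $\delta:=1/(J+2)\le\varepsilon/32$. Put $K=m^\delta$, so that $m=K^{J+2}$. Constants may depend on $\varepsilon$ and $J$, and $m$ is large.

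Let $U_0$ be obtained from $\Lambda_m$ by removing $\partial\Lambda_m$, the anchored clusters and their $*$-neighbours. Given the current set $U$, each $x\in\partial U$ *fires* at a rate $v_U(x)$ specified below, using clocks independent of the spins. When $x$ fires, its spin is revealed and it is removed. If it is minus, its whole minus cluster and all $*$-neighbours of that cluster are revealed and removed too. At every time $t$, the remaining set $U_t$ is admissible and its spins have conditional law $\mu^+_{U_t}$.

The *type* of a firing at $x$ is the largest $j\in\{1,\dots,J\}$ such that the minus cluster of $x$ reaches distance $K^j$. The type is zero if there is no such $j$. Put $q_0(x)=1$ and $q_j(x)=q_U(x,K^j)$ for $j\ge1$. By Theorem 2.6 there is $A=Cm^{1/3+\varepsilon/4}$ such that
$$\sum_{x\in S\cap\partial U}\sqrt{q_j(x)}\le A$$
for every $0\le j\le J$ and every square $S$ of side $K^j$. Define
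$$\lambda_j=K^{J-j-5},\qquad v_U(x)=\Big(\sum_{j=0}^J (A/\lambda_j)^2q_j(x)\Big)^{-1/2}.$$
Since $v_Uq_j\le\lambda_j\sqrt{q_j}/A$, we obtain:
$$\text{in each square of side }K^j,\text{ firings of type at least }j\text{ occur at rate at most }\lambda_j.\tag{3.1}$$

Run the process until time one. Let $\tau(x)$ be the time that $x$ spends in the front.

**Lemma 3.3.** *With probability at least $1-C/K$, we have $\sum_x\tau(x)^2\le A^2K^{15}\log m$.*

*Proof.* Let $N_j$ be the number of firings of type at least $j$. Clearly $N_0\le|\Lambda_m|$. For $j\ge1$, these firings remove distinct minus clusters of diameter at least $K^j$. Each such cluster crosses one of $O((m/K^j)^2)$ fixed annuli. Lemma 2.2 gives $\mathbb EN_j\le C(m/K^j)^2$ for all $j$.

Write $1/v=v\cdot v^{-2}$, and note that $m/(K^j\lambda_j)=K^7$. Then
$$\mathbb E\int_0^1\sum_{x\in\partial U_t}\frac{dt}{v_{U_t}(x)}
=\sum_{j=0}^J(A/\lambda_j)^2\,\mathbb EN_j\le CA^2K^{14}.\tag{3.2}$$

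By Cauchy–Schwarz, $\tau(x)^2\le(\int v\,dt)(\int v^{-1}dt)$, where both integrals run over the time that $x$ is in the front. The first factor is bounded by the mean-one exponential clock of $x$. All these clocks are at most $3\log m$ with probability at least $1-C/m$. Markov's inequality applied to (3.2) completes the proof. ∎

**Lemma 3.4.** *With probability at least $1-C/K$, every site removed by time one is within distance $CK^J$ of $U_0^c$.*

*Proof.* By (3.1), a firing of type $J$ occurs with probability at most $C(m/K^J)^2\lambda_J=C/K$.

Put $\theta_j=K^{j-J}$ and $n_0=2J+3$. Define $D_0=0$ and $D_{j+1}=2D_j+2n_0$. For $j<J$, consider a box of radius $(D_J+1)K^{j+1}$ and a time interval of length $\theta_{j+1}$. By (3.1), the number of type-$j$ firings there is dominated by a Poisson variable of mean
$$CK^2\lambda_j\theta_{j+1}=CK^{-2}.$$
Each such region is contained in one of $O(m^2K^J)=O(K^{3J+4})$ fixed regions of twice the size. A union bound shows that, with probability at least $1-C/K$, none of them contains more than $n_0$ type-$j$ firings. Assume this for every $j<J$, and assume that there is no firing of type $J$.

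A *chain* is a sequence of firings at increasing times, each at a site adjacent to one removed by its predecessor. Its *range* is one plus the greatest distance from its first site to a site that it removes. Ranges are subadditive under concatenation. A single firing of type $j$ has range at most $K^{j+1}+2$.

We claim that a chain with types less than $j$, lasting at most $\theta_j$, has range at most $D_jK^j$. For $j=0$ the chain is empty. Suppose that the claim holds for $j$, and take a chain with types at most $j$ lasting at most $K\theta_j$. As long as it stays within $(D_J+1)K^{j+1}$ of its first site, it contains at most $n_0$ firings of type $j$. Cut it at these firings and at the multiples of $\theta_j$. Its range up to that point is at most
$$(K+n_0+2)D_jK^j+n_0(K^{j+1}+2)\le D_{j+1}K^{j+1}.$$
It therefore never leaves that box, and the claim follows for $j+1$.

Every removed site is removed by a chain that starts next to $U_0^c$. Apply the claim with $j=J$. ∎

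*Proof of Theorem 3.2.* Corollary 2.7 gives (G2). For (G1), let $T(x)$ be the removal time of $x$, truncated at one, with $T=0$ on $U_0^c$. Let $w(x)$ be the sum of $\tau$ over the eight $*$-neighbours of $x$.

For nearest neighbours $x,y$ we have $T(y)\le T(x)+\tau(y)$. Hence $T(y)\le T(x)+w(x)$ for $*$-neighbours. If $x$ is minus, its $*$-neighbours are removed no later than $x$, so $T(y)\le T(x)$.

Thus a $*$-path from $\partial\Lambda_m$ of cost less than one ends at a site with $T<1$. By Lemma 3.4, that site is within $CK^J=Cm/K^2$ of $U_0^c$. If it lies in $\Lambda_{m/2}$, it is within $m/K=m^{1-\delta}$ of an anchored cluster. Finally, Lemma 3.3 gives
$$\sum w^2\le64A^2K^{15}\log m\le m^{2/3+\varepsilon}.$$
Both lemmas apply with probability at least $1-Cm^{-\delta}$. ∎

We next combine the weights across scales. For $x,y\in\Lambda_n$, let $\mathcal B_n(x,y)$ be the family of boxes $\Lambda_m(z)$ with
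$$m\in2^{\mathbb N},\qquad n^{1/3}/256\le m\le n,\qquad z\in\tfrac m4\mathbb Z^2,\qquad 4m\le\operatorname{dist}(z,\{x,y\})\le300m.$$
It contains boundedly many boxes of each size.

**Theorem 3.5.** *Let $n$ be large. Suppose that a plus path $\gamma\subset\Lambda_n$ joins $x$ to $y$, and that every box of $\mathcal B_n(x,y)$ is good. Then $\mathscr R(x,y)\le Cn^{2/3+\varepsilon}$.*

*Proof.* Write $d(u)=\operatorname{dist}(u,\{x,y\})$, and put
$$w=\mathbf 1_{\{d\le2n^{1/3}\}}+\sum_{B\in\mathcal B_n(x,y)}w_B .$$
The triangle inequality in $\ell^2$ gives $\sum w^2\le Cn^{2/3+\varepsilon}$.

Let $G$ be the graph of plus sites in $\Lambda_{400n}$. We show that every vertex set separating $x$ from $y$ in $G$ has weight at least one. The max-flow min-cut theorem then gives an acyclic unit flow that sends at most $w(u)$ through each site $u$. Its energy is at most $\sum w^2$, so Thomson's principle proves the theorem.

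Suppose that a separating set has weight less than one. By planar duality there is a $*$-circuit $\Gamma$, with different winding numbers about $x$ and $y$, whose plus sites lie in that set or outside $\Lambda_{400n}$. Since $w$ vanishes outside this box, $\Gamma$ has cost less than one. In particular, its sites with $d\le2n^{1/3}$ are minus. Since $\Gamma$ winds around $x$ or $y$, it reaches distance at least $d(u)$ from each of its sites $u$.

We move each $u\in\Gamma$ to a nearby site $\hat u$. If $d(u)\le n^{1/3}$ or $u\notin\Lambda_{2n}$, put $\hat u=u$. Otherwise choose a dyadic $m\in(d(u)/16,d(u)/8]$ and a box of $\mathcal B_n(x,y)$ of that size, centred within $m/8$ of $u$. Part of $\Gamma$ joins $u$ to its boundary. By (G1) there is a site $\hat u$ such that
$$|\hat u-u|\le(d(u)/8)^{1-\delta},\quad\text{and a minus path joins }\hat u\text{ to distance }d(u)/20\text{ from }u.\tag{3.3}$$
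Property (3.3) also holds when $n^{1/3}-1\le d(u)\le n^{1/3}$, because $\Gamma$ itself supplies the minus path.

For consecutive sites $u,u'$ of $\Gamma$, labelled so that $d(u)\ge d(u')$, we join $\hat u$ to $\hat u'$ without meeting $\gamma$.

- If one of $u,u'$ lies outside $\Lambda_{2n}$, use a straight segment. It avoids $\Lambda_n$.
- If $d(u)\le n^{1/3}$, use the step $uu'$. Both of its ends are minus.
- Otherwise choose a dyadic $m\in(d(u)/256,d(u)/128]$ and a box of $\mathcal B_n(x,y)$ of that size, centred within $m/8$ of $u$. By (3.3), the sites $\hat u,\hat u'$ lie in its central half, belong to anchored clusters, and are within $100m^{1-\delta}$ of each other. By (G2), a minus path in this box joins them.

In the first and third cases, the new piece and the old step both lie in $\Lambda_{d(u)/2}(u)$. The resulting closed curve is therefore homotopic to $\Gamma$ in $\mathbb R^2\setminus\{x,y\}$. It avoids $\gamma$, so its winding numbers about $x$ and $y$ agree. This is a contradiction. ∎

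## 4. Incipient infinite cluster

In this section we find many sites of $\mathfrak C$ at small resistance from the origin. We first compare $\nu$ with $\mu$.

**Lemma 4.1.** *For every increasing local event $B$, we have $\nu(B)\ge\mu(B)$. For every event $B$ depending on $\Lambda_{\lambda r}\setminus\Lambda_r$, we have $\nu(B)\le C_\lambda\mu(B)$.*

*Proof.* The first claim is the FKG inequality. For the second, mixing and (2.1) bound the probability of $B$ together with a plus arm from $0$ to $\partial\Lambda_N$ by
$$C\pi(r/2)\,\mu(B)\,\pi(2\lambda r,N)\le C_\lambda\,\mu(B)\,\pi(N).$$
Divide by $\pi(N)$ and pass to the limit. ∎

**Lemma 4.2.** *Fix $\varepsilon,\eta\in(0,1)$. Almost surely under $\nu$, for every large $N$ there are $n\in[N^{1-\eta},N]$ and a set $X\subset\mathfrak C\setminus\Lambda_{n/2}$ such that*
$$|X|\ge cn^2\pi(n),\qquad \max_{x\in X}\mathscr R(0,x)\le Cn^{2/3+\varepsilon}.$$

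*Proof.* Let $n$ be dyadic and put $A_n=\Lambda_n\setminus\Lambda_{n/2}$. Let $Y_n$ be the set of sites $x$ with $0.7n\le|x|\le0.8n$ that are joined, by a plus path in $A_n$, to a plus circuit of $A_n$ around the origin. A plus path from $0$ to infinity meets every such circuit before leaving $\Lambda_n$. Hence each $x\in Y_n$ is joined to $0$ within $\Lambda_n$.

Box-crossing and FKG give $\mathbb E_\mu|Y_n|\ge cn^2\pi(n)$. Each site of $Y_n$ has a plus arm to distance $n/8$. By mixing and (2.1),
$$\mathbb E_\mu|Y_n|^2\le Cn^2\pi(n)\sum_{|u|\le2n}\pi(|u|)\le Cn^4\pi(n)^2 .$$
The Paley–Zygmund inequality shows that the increasing event $H_n=\{|Y_n|\ge c_0n^2\pi(n)\}$ has $\mu$-probability at least $c$. By mixing, this remains true conditionally on the spins in $\Lambda_{n/4}$.

Consequently $H_n$ holds for some dyadic $n\in[N^{1-\eta},N]$ with $\mu$-probability at least $1-CN^{-c\eta}$. Lemma 4.1 gives the same bound under $\nu$. Apply Borel–Cantelli along dyadic $N$, with $\eta/2$ in place of $\eta$. Almost surely, such an $n$ exists for every large $N$.

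It remains to discard the sites $x\in Y_n$ for which $\mathcal B_n(0,x)$ contains a bad box. For each dyadic $m$, there are boundedly many grid boxes $\Lambda_m(z)$ with $4m\le|z|\le10^6m$. By Theorem 3.2, Lemma 4.1 and Borel–Cantelli, all of them are good once $m$ is large.

Any other box of $\mathcal B_n(0,x)$ has $m\le n/10^5$ and lies in $\Lambda_{301m}(x)\setminus\Lambda_{2m}(x)$. The $\mu$-probability that it is bad and that $x$ has a plus arm to distance $n/8$ is at most
$$C\pi(m)\,m^{-c}\,\pi(602m,n/8)\le Cm^{-c}\pi(n).$$
This event depends only on $A_n$, so the bound also holds under $\nu$. Sum over the boxes, which all have $m\ge n^{1/3}/256$, and over $x$. The expected number of discarded sites is at most $Cn^{2-c}\pi(n)$.

By Markov's inequality and Borel–Cantelli, fewer than $\frac12c_0n^2\pi(n)$ sites are discarded for all large dyadic $n$. Let $X$ consist of the remaining sites of $Y_n$, and apply Theorem 3.5. ∎

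**Theorem 4.3.** *Almost surely under $\nu$, we have $\mathscr R(0,\mathfrak C\setminus\Lambda_n)\le n^{2/3+o(1)}$.*

*Proof.* Apply Lemma 4.2 with $N=(2n)^{1/(1-\eta)}$. The set $X$ is nonempty and lies outside $\Lambda_n$. Let $\varepsilon,\eta\downarrow0$ along a sequence. ∎

## 5. Alexander–Orbach conjecture on Ising clusters

We now pass from volume and resistance to the return probability.

**Theorem 5.1.** *Almost surely under $\nu$, we have $p_{2t}(0,0)\le t^{-45/61+o(1)}$. Equivalently,*
$$\liminf_{t\to\infty}\frac{-2\log p_{2t}(0,0)}{\log t}\ge\frac{90}{61}>\frac43 .$$

*Proof.* Put $f(x)=(p_{2t}(0,x)+p_{2t+1}(0,x))/\deg x$. Since $\mathfrak C$ is bipartite, $f(0)=p_{2t}(0,0)/\deg0$.

Let $\rho$ be the spectral measure for which $p_k(0,0)/\deg0=\int s^k\,d\rho(s)$. Using $(1-s^2)s^{2t}\le1/t$, we bound the Dirichlet energy of $f$:
$$\mathcal E(f)=\int(1-s)(1+s)^2s^{4t}\,d\rho(s)\le\frac{2f(0)}t .$$

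Take $X$ from Lemma 4.2. Since $\sum_xf(x)\deg x=2$, some $x\in X$ has $f(x)\le2/|X|$. Also $(f(0)-f(x))^2\le\mathscr R(0,x)\,\mathcal E(f)$. Together these give
$$f(0)\le\max\Big\{\frac4{|X|},\ \frac{8\,\mathscr R(0,x)}t\Big\}.$$
By (2.2), $|X|\ge cN^{15(1-\eta)/8}$. Hence
$$p_{2t}(0,0)\le CN^{-15(1-\eta)/8}+CN^{2/3+\varepsilon}/t .$$
Since $15/8+2/3=61/24$, we choose $N=t^{24/61}$ and let $\varepsilon,\eta\downarrow0$. ∎

The proof uses only the volume exponent $15/8$ supplied by (2.2). The cluster dimension $187/96$ predicted in [22] would replace $90/61$ by $374/251>1.49$. Theorem 4.3 also rules out, for this model, the alternative $\zeta=1$ proposed for low-dimensional clusters by Aharony and Stauffer [1].

The number $2/3$ arises as $2(2-h)$, where $h=5/3$ is the boundary exponent in Lemma 2.5. For Bernoulli percolation $h=1/3$, and the bound is empty. There the expected discrepancy also has the opposite sign: simulations give $\zeta\approx0.9826$ [13], against the Alexander–Orbach value $91/96$. A disproof for Bernoulli percolation would need a lower bound on resistance, which this method does not provide.

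Along a straight front, the sum in Theorem 2.6 should have order $s^{1/6}$ rather than $s^{1/3}$. This suggests the following.

**Conjecture 5.2.** *The resistance exponent of the Ising incipient infinite cluster exists and is at most $1/3$.*

## Appendix A. Annulus estimate

This appendix proves Lemma 2.5. Take $z=0$ and put $U'=U\cap(\Lambda_{2R}\setminus\Lambda_{r/2})$. This set is admissible, because $U^c$ meets $\Lambda_{r/2}$. Let $E$ be the decreasing crossing event defining $a(0,r)$.

**Reduction to plus boundary conditions.** Conditionally on $E$, both annuli $\Lambda_{r-1}\setminus\Lambda_{r/2}$ and $\Lambda_{2R}\setminus\Lambda_R$ contain plus circuits with probability at least $c$. Here sites of $U^c$ count as plus. Given the innermost circuit in the first annulus and the outermost in the second, the law between them dominates $\mu^+_{U'}$. Hence
$$a(0,r)\le C\mu^+_{U'}(E).$$

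**Reduction to one channel.** An *inner piece* is a $*$-component of $U'\cap\Lambda_{2r}$. It is *active* if it contains a minus crossing of $\Lambda_{2r}\setminus\Lambda_r$. An *outer piece* is a $*$-component of $U'\setminus\Lambda_{R/2}$. It is *active* if it contains a minus crossing of $\Lambda_R\setminus\Lambda_{R/2}$.

Take an inner piece $P$ and an outer piece $P'$ in the same $*$-component of $U'$. By admissibility, no $*$-circuit in $U'$ surrounds a site outside $U'$. Thus the $*$-component $D$ of $U'\setminus P$ containing $P'$ touches $P$ along a single arc $I$. Likewise, the $*$-component $D_0$ of $D\setminus P'$ adjacent to $I$ touches $P'$ along a single arc $I'$. Either arc may reduce to a corner.

Consider the Ising model on $D$ with minus along $I$ and plus elsewhere. Let $g(P,P')$ be the probability that a minus path in $D_0$ joins $I$ to $I'$. Let $b(P')$ be the probability that $P'$ is active when all of $U'\setminus P'$ is minus.

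On $E$, some active $P$ is joined to some active $P'$ by such a crossing. The Markov property and monotonicity give
$$\mu^+_{U'}(E)\le\sum_{P,P'}\mu^+_{U'}(P\text{ is active})\,g(P,P')\,b(P')\le C\max_{P,P'}g(P,P').$$
The last inequality is Lemma 2.2, since distinct active pieces contain distinct crossing clusters. It suffices to prove that $g\le Ch(0,r)^{5/3}+\theta$ for large $r$, uniformly in the channel. There are three cases.

**A channel pinched at a corner.** Suppose that every $*$-path from $I$ to $I'$ in $D_0$ passes through one corner $u$. If $u\notin\Lambda_{R/4}$, the boundary condition is plus within distance $R/8$ of $u$. If $u\in\Lambda_{R/4}$, the part of $D$ beyond $u$ has no nearest-neighbour interaction with the rest, so its whole boundary condition is plus. In both situations, plus circuits in dyadic annuli around $u$ give $g\le Cr^{-c}$.

In the remaining cases, discard the parts of $D$ attached only at corners. They have no effect on $g$. Then $D$ is simply connected, and $D_0$ is a topological rectangle with ends $I,I'$ and two plus sides. Its *midline* is the curve from $I$ to $I'$ on which the two sides have equal harmonic measure. Let $W$ be the part of the midline with $R/6\le|w|\le R/3$. Fix a small $\eta>0$.

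**A thin channel.** Suppose that every $w\in W$ is within $\eta R$ of $\partial D_0$. By the Beurling estimate, Brownian motion from $w$ leaves $D_0$ before moving distance $C_0\eta R$ with probability at least $3/4$. It then exits through a side, so each side has harmonic measure at least $3/8$. Each side is therefore reached within that distance with positive probability.

Hence a curve in $D_0\cap\Lambda_{C_0\eta R}(w)$ joins the two sides, and every crossing from $I$ to $I'$ meets this box. Choose $c/\eta$ such boxes whose fourfold enlargements are disjoint. Each is surrounded by a plus circuit with conditional probability at least $c$. Thus $g\le e^{-c/\eta}$ for large $r$. Fix $\eta$ so that this is at most $\theta$.

**A channel with a deep point.** Suppose that some $w\in W$ has distance at least $\eta R$ from $\partial D_0$. Let $\varphi:D\to\mathbb D$ be conformal with $\varphi(w)=0$. The arc $\varphi(I)$ has length at most $2\pi h(0,r)$.

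With probability at least $c$, Brownian motion from $w$ closes a loop around the origin before approaching $I$ or $I'$. Such a loop meets a side of $D_0$. Since $w$ is on the midline, each side has harmonic measure at least $c/2$ in $D_0$.

A shortest segment from $\varphi(I)$ to $\varphi(I')$ separates the images of the two sides in $\varphi(D_0)$. Brownian motion from $0$ must therefore hit it with probability at least $c/2$. The segment starts on $\partial\mathbb D$, so its hitting probability is at most a constant times its length. Consequently
$$\operatorname{dist}(\varphi(I),\varphi(I'))\ge c_1,$$
where $c_1$ does not depend on $\eta$ or $M$. So $g$ is at most the probability that the image of the minus cluster of $I$ reaches distance $c_1$ from $\varphi(I)$.

Suppose that the required bound fails along a sequence with $r\to\infty$. The domains $(D-w)/R$ are uniformly bounded and contain a disc of radius $\eta$ about $0$. Pass to a subsequence along which they converge in the Carathéodory sense, and along which $\varphi(I)$ converges to an arc of length $\ell$. We may assume that $\ell\le c_1/10$, since otherwise the bound is trivial.

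If $\ell>0$, items 5 and 6 of Theorem 2.1 give $\limsup g\le C\ell^{5/3}$. If $\ell=0$, enlarge the minus arc until its image has a fixed small length $\ell'$. This only increases $g$. The same argument gives $\limsup g\le C\ell'^{\,5/3}$, and we let $\ell'\downarrow0$. In both cases
$$\limsup g\le C\ell^{5/3}\le C\liminf h(0,r)^{5/3},$$
which contradicts the choice of the sequence. ∎
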